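\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^d}
\newcommand{\E}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\VV}{\mathbb V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fd}{\mathfrak d}
\newcommand{\da}{[\mathfrak a]}
\newcommand{\nn}{\mathbf n}
\newcommand{\ee}{\mathbf e}
\newcommand{\FF}{\mathbf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dt}{\Delta t}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
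\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Optimal rate for doubly nonlinear degenerate equations]
{The optimal convergence rate of finite volume schemes for doubly
nonlinear degenerate hyperbolic-parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study implicit finite volume approximations of periodic entropy solutions of
$\partial_tu+\Div\ff(u)=\Div\fa(\nabla A(u))$, where $\fa$ is of $p$-Laplace
type and $A$ is merely continuous and nondecreasing. For $BV$ data with a finite
diffusion measure, we prove that the $L^\infty(0,T;L^1)$ error is $O(h^{1/2})$,
for every $p\in(1,\infty)$ and in every dimension. This order is sharp, and the
constant is uniform with respect to the degeneracy of $A$. The result covers
suitably penalized discrete duality (DDFV) schemes on unstructured well-centred
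meshes, control volume schemes on acute meshes, and Cartesian schemes. These
schemes need not be order preserving. The proof combines a nonlocal comparison
problem, an exact chain rule on each cell, and an estimate of the curvature of
level sets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The subject of this paper is the problem
\begin{equation}\label{eq:P}
\begin{cases}
\partial_tu+\Div\ff(u)-\Div\fa(\nabla A(u))=0&\text{in }\Pi:=(0,T)\times\T,\\
u|_{t=0}=u_0&\text{in }\T,
\end{cases}
\end{equation}
on the torus $\T=\R^d/\mathbb Z^d$, $d\ge1$. The flux $\ff:\R\to\R^d$ is
Lipschitz continuous. Since solutions are bounded, this includes locally
Lipschitz fluxes. Of the function $A:\R\to\R$ we require only that it be
\emph{continuous and nondecreasing}. The field $\fa$ has the form
$\fa(\xi)=k(|\xi|)\xi$, where $\varphi(s):=sk(s)$ belongs to $C^1(0,\infty)$
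and, for some $p\in(1,\infty)$ and $\alpha\in(0,1)$,
\begin{gather}
\alpha\le s\varphi'(s)/\varphi(s)\le1/\alpha,\label{eq:U}\\
\alpha s^{p-1}\le\varphi(s)\le s^{p-1}/\alpha.\label{eq:growth}
\end{gather}
The model case is $k(s)=s^{p-2}$. The initial datum satisfies
\begin{equation}\label{eq:BV}
u_0\in BV(\T),\qquad |u_0|\le M.
\end{equation}
For the sharp estimate we also assume that
\begin{equation}\label{eq:data}
A(u_0)\in W^{1,p}(\T),\qquad \mu_0:=\Div\fa(\nabla A(u_0))\ \text{is a finite measure}.
\end{equation}
This is the usual condition for Lipschitz continuity in time, cf.\
\cite{EK,KRS1}. It allows $u_0$ to jump across intervals on which $A$ is constant.

Scalar conservation laws, the porous medium and fast diffusion equations, Stefan
problems, and the $p$-Laplace and polytropic filtration equations all have the
form \eqref{eq:P}. In general, shocks, free boundaries and points of gradient
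degeneracy occur in the same solution. Well-posedness in the class of entropy
solutions goes back to Kruzhkov \cite{Kr} for $A=0$ and to Carrillo \cite{Ca}
for $\fa(\xi)=\xi$. Andreianov, Bendahmane and Karlsen \cite{ABK} treated the
doubly nonlinear equation with Dirichlet conditions. They also proved the
convergence of discrete duality finite volume (DDFV) schemes, built on those of
\cite{DO,ABH}. For other convergence theorems see \cite{EK,EGHM,DrE}. All of
these rest on compactness and give no rate.

Our goal is to determine the rate. Let us recall what is known. For $A=0$,
Kuznetsov \cite{Ku} obtained the order $1/2$ for monotone schemes on Cartesian
grids. On unstructured meshes, the best published order that we know of is
$1/4$ for nonlinear fluxes \cite{CCL,Vi,CH,EGH}, although $1/2$ is available
for linear advection \cite{MV}. For $\fa(\xi)=\xi$, strongly degenerate
$A\in C^1$ and uniform grids, the order $1/11$ in one dimension \cite{KKR} was
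raised to $1/3$ by Karlsen, Risebro and Storr\o sten \cite{KRS1}. The same
authors obtained the order $2/(19+d)$ in dimension $d$ \cite{KRS2}, and left
the optimal order as an open problem. For $p\ne2$, energy methods give error
bounds for the $p$-Laplace equation itself, see e.g.\ \cite{BL}. We know of no
error estimate of any order for \eqref{eq:P} with $p\neq2$ in the presence of shocks.

We prove (Theorem~\ref{th:main}) that, for the schemes of Section~\ref{sec:schemes},
\[
\sup_{0\le t\le T}\|u_h(t)-u(t)\|_{L^1}\le C\,h^{1/2},
\]
where $h$ is the larger of the mesh size and the time step. The exponent is
independent of $p$, $d$ and $A$, and it cannot be increased. The constant
depends on $A$ only through a bound on $A(M)-A(-M)$. The meshes may be
unstructured and need not be quasi-uniform. Without \eqref{eq:data} we still
obtain an algebraic rate (Corollary~\ref{cor:BV}).

The general strategy is the doubling of variables of \cite{Kr,Ku,Ca}. There are
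two obstacles. For $p\ne2$ and $d\ge2$, the schemes are in general not order
preserving, so we have no discrete $L^1$ contraction and no discrete $BV$ bound.
Moreover, as emphasized in \cite{KRS2}, the cancellation between the two
parabolic dissipation terms relies on the chain rule, which fails on a mesh. We
compare the discrete solution with the solution of a problem that is continuous
in space and has a large nonlocal viscosity. This allows us to test the latter
problem with \emph{any} distribution of Kruzhkov constants lying between the
nodal values of a cell. One particular distribution makes the defect in the
chain rule orthogonal to the discrete diffusive flux. The defect can then be
integrated by parts, and bounded by the dissipation and by the curvature of the
level sets of the comparison function.

Section~\ref{sec:sol} recalls the notion of solution and proves the curvature
estimate. The schemes are described in Section~\ref{sec:schemes}, and the
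discrete calculus in Section~\ref{sec:calc}. Section~\ref{sec:comp} introduces
the comparison problem. Section~\ref{sec:key} contains the central inequality,
from which the error estimate is deduced in Section~\ref{sec:main}. Optimality
and the limits of the result are discussed in Section~\ref{sec:rem}. Two
approximation lemmas are proved in Appendix~A.

\section{Entropy solutions and regularized diffusion operators}\label{sec:sol}

We write $\|\cdot\|_1$ for the norm of $L^1(\T)$ and for the total mass of a
measure. We set $H=\one_{(0,\infty)}$, $\psi(s)=s\varphi(s)$ and
$\mathfrak q_c(s)=\sign(s-c)(\ff(s)-\ff(c))$.

\begin{defi}
An \emph{entropy solution} of \eqref{eq:P} is a function
$u\in L^\infty(\Pi)\cap C([0,T];L^1)$ such that $u(0)=u_0$,
$A(u)\in L^p(0,T;W^{1,p})$ and, for all $c\in\R$,
\begin{equation}\label{eq:entropy}
\partial_t|u-c|+\Div\mathfrak q_c(u)
\le\Div\bigl[\sign(A(u)-A(c))\,\fa(\nabla A(u))\bigr]\quad\text{in }\mathcal D'(\Pi).
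\end{equation}
\end{defi}

Large values of $|c|$ give the weak formulation, so this is the definition of
\cite{ABK} without its boundary part. We borrow one result from that paper. Two
entropy solutions $u,\hat u$ satisfy the local Kato inequality
\[
\partial_t(u-\hat u)^++\Div\Bigl[H(u-\hat u)\bigl(\ff(u)-\ff(\hat u)\bigr)
-H(w-\hat w)\bigl(\fa(\nabla w)-\fa(\nabla\hat w)\bigr)\Bigr]\le0,
\]
where $w=A(u)$ and $\hat w=A(\hat u)$. This is the interior step of
\cite[Appendix~A]{ABK}, which does not use the boundary condition. On the torus
it yields uniqueness and
\begin{equation}\label{eq:contraction}
\|u(t)-\hat u(t)\|_1\le\|u(0)-\hat u(0)\|_1.
\end{equation}

The formula $\fa(\xi)=k(|\xi|)\xi$ makes sense in any Euclidean space, and we
use it in this generality. In this section $C$ depends only on $d$ and $\alpha$.

\begin{lem}\label{lem:alg}
Assume \eqref{eq:U}. For vectors $P,Q$ put
\[
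s=|P|+|Q|,\qquad \da=\fa(P)-\fa(Q),\qquad \fd=\da\cdot(P-Q).
\]
\begin{enumerate}
\item[(i)] $s|\da|\le C\sqrt{\psi(s)\,\fd}$.
\item[(ii)] $\psi(s)\le C(\psi(|P|)+\fd)$. If one of $|P|,|Q|$ is at least
twice the other, then $\psi(s)\le C\fd$.
\item[(iii)] $-\fa(Q)\cdot P\le\fd/2$.
\end{enumerate}
\end{lem}

\begin{proof}
The symmetric matrix $D\fa(\xi)$ has eigenvalues in
$[\alpha k(|\xi|),k(|\xi|)/\alpha]$, and
$t^{1/\alpha-1}\le k(ts)/k(s)\le t^{\alpha-1}$ for $0<t\le1$. Integration along
the segment $[Q,P]$ gives the standard bounds (cf.\ \cite{DiE})
$|\da|\le Ck(s)|P-Q|$ and $k(s)|P-Q|^2\le C\fd$. They imply (i). They also
imply the second claim of (ii), since then $|P-Q|\ge s/3$. The first claim
follows because $\psi(s)\le C\psi(|P|)$ when $|Q|\le2|P|$.

In (iii) we may assume $P\cdot Q<0$. Then
$\fd\ge\psi(|P|)+\psi(|Q|)+|\fa(Q)\cdot P|$, while
$|\fa(Q)\cdot P|\le\psi(\max\{|P|,|Q|\})$.
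\end{proof}

Call a pair $(A,\fa)$ \emph{regular} if $A$ is smooth with
$0<\inf A'\le\sup A'<\infty$, and if $k$ is smooth and positive, is constant
near $0$ and near $\infty$, and satisfies \eqref{eq:U}. We fix regular pairs
$(A_\nu,\fa_\nu)$, $\nu\in\mathbb N$, with the same $\alpha$, that converge
locally uniformly to the given pair $(A,\fa)$. To obtain $k_\nu$, restrict
$r\mapsto\log k(e^r)$ to $[-\nu,\nu]$, extend it by constants and mollify. The
slope stays in $[\alpha-1,1/\alpha-1]$, which is \eqref{eq:U}.

For a regular pair and $v\in C^\infty(\T)$ we use throughout the notation
\begin{equation}\label{eq:notation}
\begin{gathered}
w=A(v),\qquad Q=\nabla w,\qquad\sigma=\fa(Q),\qquad g=\Div\sigma,\\
\nn=\frac Q{|Q|},\qquad\cK(v)=\int_{\T}|\sigma|\,|\nabla\nn|^2.
\end{gathered}
\end{equation}
Both $\nn$ and $\nabla\nn$ are set to zero on $\{Q=0\}$.

\begin{lem}\label{lem:hess}
For a regular pair and smooth $v$ with $|v|\le M$,
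\begin{gather}
|\nabla\sigma|+k(|Q|)|D^2w|\le C\bigl(|g|+|\sigma||\nabla\nn|\bigr)\quad\text{a.e.},\label{eq:hess}\\
\|\sigma\|_1-\varphi(1)\le\int_{\T}\psi(|Q|)\le\bigl(A(M)-A(-M)\bigr)\|g\|_1.\label{eq:energy}
\end{gather}
\end{lem}

\begin{proof}
We have $D^2w=0$ a.e.\ on $\{Q=0\}$. Elsewhere
$(\mathrm{Id}-\nn\otimes\nn)D^2w=|Q|\nabla\nn$. By symmetry of $D^2w$, this
gives $|D^2w|\le|w_{\nn\nn}|+C|Q||\nabla\nn|$, where
$w_{\nn\nn}=D^2w\,\nn\cdot\nn$. Since
$g=\varphi'(|Q|)w_{\nn\nn}+|\sigma|\Div\nn$, we get \eqref{eq:hess}. For
\eqref{eq:energy}, use $\varphi\le\varphi(1)+\psi$ and
$\int\psi(|Q|)=-\int g\,(w-A(0))$.
\end{proof}

The next lemma retains the dissipation that is discarded in the usual $BV$
estimate. The same geometric quantity is familiar from the Sternberg--Zumbrun
inequality \cite{SZ}.

\begin{lem}\label{lem:res}
Let $(A,\fa)$ be regular, $\lambda>0$ and $\phi\in C^\infty(\T)$. The equation
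$v-\lambda\Div\fa(\nabla A(v))=\phi$ has a unique smooth solution
$v=\cR_\lambda\phi$. The map $\cR_\lambda$ preserves order and constants, is
nonexpansive in $L^1$, and
\begin{equation}\label{eq:curv}
\|\nabla v\|_1+\alpha\lambda\,\cK(v)\le\|\nabla\phi\|_1.
\end{equation}
\end{lem}

\begin{proof}
In terms of $w$, this is the Euler--Lagrange equation of a uniformly convex
functional on $H^1(\T)$. Testing the difference of two equations with
approximations of $H(w-\hat w)$ gives the order and contraction properties.
In particular $w$ is bounded, and it is then smooth by classical elliptic theory
\cite{LU}.

Differentiation gives
$\partial_iv-\lambda\Div(D\fa(Q)\nabla Q_i)=\partial_i\phi$. Let
$B(\xi)=(|\xi|^2+\eta^2)^{1/2}$ with $\eta>0$. Multiply by $(\partial_iB)(Q)$,
sum over $i$ and integrate. The matrix with entries
$D^2B(Q)\partial_lQ\cdot\partial_rQ$ is nonnegative, and
$D\fa\ge\alpha k\,\mathrm{Id}$. Hence
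\[
\int\nabla v\cdot\nabla B(Q)+\alpha\lambda\int k(|Q|)\sum_lD^2B(Q)\partial_lQ\cdot\partial_lQ
\le\|\nabla\phi\|_1.
\]
As $\eta\to0$, the first integrand tends to $|\nabla v|$, because
$Q=A'(v)\nabla v$. The second is nonnegative and tends to
$|\sigma||\nabla\nn|^2$ on $\{Q\neq0\}$. Fatou's lemma concludes the proof.
\end{proof}

The following two lemmas are proved in Appendix~A. An index $\nu$ indicates
that the pair $(A_\nu,\fa_\nu)$ is used.

\begin{lem}\label{lem:compact}
Let $v_\nu\to v$ in $L^1(\Pi)$, where $|v_\nu|\le M$ and each $v_\nu(t)$ is
smooth. Suppose that $\sup_t\|g_\nu(t)\|_1+\int_0^T\cK_\nu(v_\nu)\,dt$ is
bounded. Then $A(v)\in L^p(0,T;W^{1,p})$ and
$\sigma_\nu\to\fa(\nabla A(v))$ in $L^1(\Pi)$.
\end{lem}

\begin{lem}\label{lem:init}
Assume \eqref{eq:BV}.
\begin{enumerate}
\item[(i)] For each $\lambda>0$ there is $u_\lambda$ with $|u_\lambda|\le M$,
$|u_\lambda|_{BV}\le|u_0|_{BV}$, $A(u_\lambda)\in W^{1,p}$ and
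$u_\lambda-\lambda\Div\fa(\nabla A(u_\lambda))=u_0$.
\item[(ii)] Under \eqref{eq:data}, there are smooth functions $v_\nu^0$
converging to $u_0$ in $L^1$ such that, for large $\nu$,
\[
|v_\nu^0|\le M,\qquad\|\nabla v_\nu^0\|_1\le|u_0|_{BV},\qquad
\|\Div\fa_\nu(\nabla A_\nu(v^0_\nu))\|_1\le\|\mu_0\|_1+1.
\]
\end{enumerate}
\end{lem}

\section{The finite volume schemes}\label{sec:schemes}

We list the properties that the proof uses, in a form close to that of gradient
schemes \cite{DrE}, and then verify them on examples. A single constant
$\Lambda\ge1$ measures the regularity of the scheme.

\subsection{Meshes and discrete gradients}
A \emph{mesh} consists of the following objects.

$\bullet$ A finite set of \emph{nodes} $x_j\in\T$, and a finite partition of
$\T$ into \emph{cells} $D$ of measure $m_D$. Each cell has a set $V_D$ of at
most $\Lambda$ node indices. We regard $D\cup\{x_j:j\in V_D\}$ as a subset of
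$\R^d$, of diameter $h_D<1/2$, and we fix a point $x_D\in D$.

$\bullet$ Measurable \emph{weights} $\chi_j\ge0$ with $\sum_j\chi_j=1$ and
$m_j:=\int\chi_j>0$, such that $\chi_j=0$ a.e.\ on $D$ unless $j\in V_D$.

$\bullet$ A Euclidean space $\E\supset\R^d$, and \emph{discrete gradients}
$\nabla_Dz=\sum_{j\in V_D}z_j\ee_{D,j}\in\E$ of nodal vectors $z=(z_j)$. The
projection of $\nabla_Dz$ on $\R^d$ is denoted by $\nabla^0_Dz$. The other
components, if any, serve as a penalization.

We drop the index $D$ from $\ee_{D,j}$ and require:
\begin{enumerate}
\item[(G1)] (exactness on affine functions) $\sum_{j\in V_D}\ee_j=0$ and
$\sum_{j\in V_D}(\xi\cdot x_j)\ee_j=\xi$ for all $\xi\in\R^d$;
\item[(G2)] (duality with constant fields) $\sum_Dm_D\nabla^0_Dz=0$ for all $z$;
\item[(G3)] (acuteness) $|\ee_j|\le\Lambda/h_D$, and
$\ee_i\cdot\ee_j\le-1/(\Lambda h_D^2)$ for $i\neq j$ in $V_D$.
\end{enumerate}

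\subsection{Discrete convection and the scheme}
For a nodal vector $u$ put
\[
u_D^-=\min_{j\in V_D}u_j,\quad u_D^+=\max_{j\in V_D}u_j,\quad
I_D=[u_D^-,u_D^+),\quad\omega_D=u_D^+-u_D^-.
\]
A \emph{numerical flux} is a family of continuous maps
$\FF_D:\R^{V_D}\to\E$ such that
\begin{enumerate}
\item[(F1)] $|\FF_D(u)-\ff(c)|\le\Lambda\omega_D$ for $u_D^-\le c\le u_D^+$;
\item[(F2)] $(\ff(c)-\FF_D(u))\cdot\nabla_DH(u-c)\ge\omega_D/(\Lambda h_D)$ for $c\in I_D$.
\end{enumerate}
Condition (F2) is a strict form of Osher's E-flux condition \cite{Os}.

Given $\Dt>0$ and a vector $u^0$, the scheme requires that each pair
$(\bar u,u)=(u^{n-1},u^n)$, $n\ge1$, satisfy
\begin{equation}\label{eq:scheme}
\sum_jm_j\frac{u_j-\bar u_j}{\Dt}z_j
+\sum_Dm_D\bigl(\fa(\nabla_DA(u))-\FF_D(u)\bigr)\cdot\nabla_Dz=0\quad\text{for all }z.
\end{equation}
We set $h=\max\{\Dt,\max_Dh_D\}$ and $u_h(t)=u^{\lceil t/\Dt\rceil}$. The
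distance from a nodal vector $u$ to a function $v$ is
\[
\err(u,v)=\sum_j\int_{\T}\chi_j(x)\,|u_j-v(x)|\,dx\ \ge\ \Bigl\|\sum_ju_j\chi_j-v\Bigr\|_1.
\]
The hypotheses and the scheme are invariant under the symmetry
\begin{equation}\label{eq:sym}
u\mapsto-u,\quad\ff\mapsto-\ff(-\,\cdot),\quad A\mapsto-A(-\,\cdot),\quad
\FF_D\mapsto-\FF_D(-\,\cdot).
\end{equation}
For (F2), this is seen by taking left limits in $c$.

\subsection{Examples}\label{sec:ex}\mbox{}

$\bullet$ \emph{Control volume schemes.} Let the cells be the simplices of a
shape regular triangulation whose dihedral angles are uniformly acute. For
$d=1$, any grid is allowed. The nodes are the vertices, $\chi_j$ is the
indicator function of the barycentric dual volume, $\E=\R^d$, and $\nabla_D$ is
the gradient of the affine interpolant. Then (G1)--(G3) are immediate.

$\bullet$ \emph{Cartesian schemes in any dimension.} Let $D$ be a grid cube
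with side $\ell$ and vertices $x_D+\ell\varsigma/2$, $\varsigma\in\{\pm1\}^d$,
and let $\chi_j$ be the indicator functions of the dual cubes. In
$\E=\R^{2^d-1}$ take
\[
\ee_\varsigma=2^{1-d}\ell^{-1}\Bigl(\prod\nolimits_{i\in S}\varsigma_i\Bigr)_{\emptyset\ne S\subset\{1,\dots,d\}},
\]
where the singletons $S$ correspond to $\R^d$. Properties (G1) and (G2) are
clear, and $\ee_\varsigma\cdot\ee_{\varsigma'}=-4^{1-d}\ell^{-2}$ for
$\varsigma\ne\varsigma'$.

$\bullet$ \emph{DDFV schemes for $d=2,3$.} Take a periodic double mesh as in
\cite[Section~3]{ABK}. It consists of simplices $K$, with nodes $x_K$ at their
circumcentres, and of Vorono\"\i\ volumes $K^*$, with nodes at the vertices. We
assume shape regularity. We also assume that the circumcentre of each simplex
and of each face has barycentric coordinates bounded away from zero. Set
$\chi_K=\frac1d\one_K$ and $\chi_{K^*}=\frac{d-1}d\one_{K^*}$. Then $\err$
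controls the $L^1$ errors of both the primal and the dual approximation.

The cells are the diamonds. The diamond $D$ of a face $F=K|L$ is the convex
hull of $F$, $x_K$ and $x_L$, and $V_D$ consists of $K$, $L$ and the vertices
of $F$. The DDFV gradient is
\[
\nabla_D^0z=\frac{z_L-z_K}{|x_L-x_K|}\,\nu_{KL}+\nabla_Fz,
\]
where $\nu_{KL}$ is the unit normal to $F$ pointing towards $L$, and
$\nabla_Fz$ is the tangential gradient of the affine interpolant on $F$. It is
exact on affine functions. By \cite[Sections~3.3 and 4.1]{ABK},
\begin{equation}\label{eq:ddfv}
m_D\nabla^0_Dz=\frac1d|F|(z_L-z_K)\nu_{KL}
+\frac{d-1}d\sum_{K^*|L^*}\bigl|D\cap K^*|L^*\bigr|\,(z_{L^*}-z_{K^*})\nu_{K^*L^*},
\end{equation}
where $K^*|L^*$ runs over the dual interfaces. This gives (G2), since the
normal has zero integral over the boundary of each volume.

The segment $[x_K,x_L]$ meets $F$ at the circumcentre of $F$. Write this point
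as a convex combination in two ways, $t_Kx_K+t_Lx_L=\sum_{j\in F}t_jx_j$. All
the coefficients are bounded away from zero. In $\E=\R^{d+1}$ define
\begin{equation}\label{eq:pen}
\nabla_Dz=\Bigl(\nabla_D^0z,\ \frac\vartheta{h_D}\Bigl(t_Kz_K+t_Lz_L-\sum_{j\in F}t_jz_j\Bigr)\Bigr).
\end{equation}
The new component vanishes on affine functions, so (G1) holds. For a primal
node $i$ and a dual node $j$ we have
$\ee_i\cdot\ee_j=-\vartheta^2t_it_j/h_D^2$. For two distinct nodes of the same
kind we have $\ee_i\cdot\ee_j\le(-c+\vartheta^2)/h_D^2$ with $c>0$, because $F$
is a segment or a uniformly acute triangle. Thus (G3) holds for any fixed small
$\vartheta>0$.

$\bullet$ \emph{Numerical fluxes.} Write
$\nabla_D^0z=\sum_{i<j}b_{ij}(z_j-z_i)$ with $i,j\in V_D$ and
$|b_{ij}|\le C/h_D$. This is always possible, and \eqref{eq:ddfv} is such a
formula. Let $g_{ij}(s,s')$ be nondecreasing in $s$, nonincreasing in $s'$ and
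$C/h_D$-Lipschitz, with $g_{ij}(s,s)=\ff(s)\cdot b_{ij}$. The Godunov,
Engquist--Osher and Lax--Friedrichs fluxes qualify. Fix $\mu>0$. By (G3), the
kernel of $\nabla_D$ consists of the constants. So we can define $\FF_D(u)$ in
the range of $\nabla_D$ by
\begin{equation}\label{eq:flux}
-\FF_D(u)\cdot\nabla_Dz=\sum_{i<j}\Bigl(g_{ij}(u_i,u_j)+\frac\mu{h_D}(u_i-u_j)\Bigr)(z_i-z_j).
\end{equation}
That range contains $\R^d$ by (G1), and
\[
(\ff(c)-\FF_D(u))\cdot\nabla_Dz=\sum_{i<j}\Bigl(g_{ij}(u_i,u_j)-g_{ij}(c,c)+\frac\mu{h_D}(u_i-u_j)\Bigr)(z_i-z_j).
\]
Together with \eqref{eq:osc} below, this gives (F1). For $z=H(u-c)$ every term
is nonnegative, and the pair of extreme values contributes at least
$\mu\omega_D/h_D$. This gives (F2).

\smallskip
We enlarge $\Lambda$, in terms of $d$ and $\Lip\ff$, so that
$\Lambda\ge\Lip\ff$ and so that the Cartesian schemes with the Lax--Friedrichs
flux and $\mu=1$ are admissible. \emph{In Sections
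\ref{sec:calc}--\ref{sec:key}, $C$ depends only on $d$, $\alpha$ and $\Lambda$.}

\section{Discrete calculus}\label{sec:calc}

\subsection{The maximum principle}
Put $c_{ij}=-\ee_i\cdot\ee_j$. By (G1) and (G3),
\begin{equation}\label{eq:osc}
\begin{gathered}
\nabla_Dz\cdot\nabla_Dz'=\sum_{i<j}c_{ij}(z_i-z_j)(z_i'-z_j'),\\
C^{-1}\osc_{V_D}z\le h_D|\nabla_Dz|\le C\osc_{V_D}z.
\end{gathered}
\end{equation}

\begin{prop}\label{prop:exist}
For every $\bar u$, \eqref{eq:scheme} has a solution $u$. Every solution
satisfies $\min\bar u\le u_j\le\max\bar u$.
\end{prop}

\begin{proof}
Take $z=H(u-c)$ with $c=\max\bar u$. The diffusion term is nonnegative by
\eqref{eq:osc}, and the convection term is nonnegative by (F2) and (G2). Hence
$\sum_jm_j(u_j-\bar u_j)H(u_j-c)\le0$, which forces $u\le c$. The lower bound
follows from \eqref{eq:sym}. These bounds persist when $\Dt$ is deformed to
$0$, so the Brouwer degree gives existence.
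\end{proof}

We do not claim uniqueness. Our estimates hold for every discrete solution.

\subsection{A chain rule on one cell}
Let $A$ be strictly increasing and $\omega_D>0$. For $\xi\in\R$ define
\begin{equation}\label{eq:cell}
\begin{gathered}
P=\nabla_DA(u),\qquad q(\xi)=\nabla_DH(A(u)-\xi),\qquad
\pi(\xi)=\frac{P\cdot q(\xi)}{|P|^2},\\
\Theta(\xi)=\int_\xi^\infty\pi,\qquad\Gamma(\xi)=\int_{-\infty}^\xi(q-\pi P).
\end{gathered}
\end{equation}
The density $\fa(P)\cdot q=\psi(|P|)\pi$ is a discrete version of the parabolic
dissipation measure of \cite{Ca,CP}. The function $\Gamma'=q-\pi P$ is the
defect in the chain rule.

\begin{lem}\label{lem:chain}
The function $\pi$ is a probability density. The functions $q,\pi,\Gamma$
vanish outside $A(I_D)$, and
\begin{equation}\label{eq:orth}
\fa(P)\cdot\Gamma'=\fa(P)\cdot\Gamma=0.
\end{equation}
On $A(I_D)$ we have
\begin{equation}\label{eq:chain}
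|\Gamma'|\le|q|\le\frac C{h_D},\qquad\frac1{h_D}\le C\pi|P|,\qquad|\Gamma|\le C|P|.
\end{equation}
\end{lem}

\begin{proof}
Outside $A(I_D)$, the vector $H(A(u)-\xi)$ is constant on $V_D$, so $q=0$.
Next, $\int q=\sum_j\ee_j(A(u_j)-A(u_D^-))=P$. Hence $\int\pi=1$, and $\Gamma$
vanishes outside $A(I_D)$. Since $\Gamma'$ is the orthogonal projection of $q$
on $P^\perp$, we obtain \eqref{eq:orth} and the first bound. In the expression
\eqref{eq:osc} for $P\cdot q(\xi)$, all terms are nonnegative. For
$\xi\in A(I_D)$, the pair of extreme values gives
$P\cdot q\ge|A(I_D)|/(\Lambda h_D^2)\ge|P|/(Ch_D)$. Finally,
$|\Gamma|\le C|A(I_D)|/h_D\le C|P|$.
\end{proof}

\subsection{Test functions}
Let $\eps\in(0,1/(4\Lambda)]$ be a number that will be fixed in
Section~\ref{sec:key}. The constants $C$ do not depend on it. We use scales
$\tau,\delta,R$ such that
\begin{equation}\label{eq:scales}
h\le\eps^2\tau,\qquad\tau\le\eps^2,\qquad\delta=\sqrt\tau,\qquad R=2\Lambda\tau\le\delta/2.
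\end{equation}
Let $\varpi(z)=c_d\exp(-\sqrt{1+|z|^2})$ have integral one on $\R^d$. Put
$J(z)=R^{-d}\varpi(z/R)$, so that
\begin{equation}\label{eq:J}
\tau|\nabla J|\le J/(2\Lambda).
\end{equation}
Convolutions with $J$ are taken over $\R^d$. Let $\rho$ be the periodization of
$\delta^{-d}\varpi(\cdot/\delta)$, and let $\rho_D(y)=\rho(x_D-y)$. Since
$|\nabla\varpi|\le\varpi$ and $|D^2\varpi|\le C\varpi$, we have
$\delta|\nabla\rho_D|\le\rho_D$ and
\begin{equation}\label{eq:rho}
|\rho_D(y-z)-\rho_D(y)|+\delta|\nabla\rho_D(y-z)-\nabla\rho_D(y)|
\le C\frac{|z|}\delta e^{|z|/\delta}\rho_D(y).
\end{equation}
In particular, $J*\rho_D\le C\rho_D$ and $\sum_Dm_D\rho_D\le C$.

\begin{lem}\label{lem:kernel}
Let $r_D(y)=\sum_{j\in V_D}\ee_j\rho(x_j-y)+\nabla\rho_D(y)$. Each of the kernels
\[
K=\tau^{-1}(J*\rho_D-\rho_D),\qquad K=\nabla(J*\rho_D-\rho_D),\qquad K=r_D
\]
satisfies $|K|\le C\rho_D$, and
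$\bigl|\int K\cdot\Psi\bigr|\le C\delta\int\rho_D|\nabla\Psi|$ for all
Lipschitz $\Psi$.
\end{lem}

\begin{proof}
We have $\int J|z|^le^{|z|/\delta}dz\le C\tau^l$ for $l=1,2$, and
$\tau/\delta=\delta$. For the second kernel, the claims follow from
\eqref{eq:rho} and an integration by parts. For the other two, start from
\[
\rho_D(y-z)-\rho_D(y)+z\cdot\nabla\rho_D(y)
=-\Div_y\Bigl(z\int_0^1\bigl(\rho_D(y-tz)-\rho_D(y)\bigr)dt\Bigr).
\]
Integrating the left side against $\tau^{-1}J(z)\,dz$ gives the first kernel.
Taking $z=x_j-x_D$, multiplying by $\ee_j$ and summing gives $r_D$, by (G1). In
both cases \eqref{eq:rho} shows that $|K|\le C\rho_D$ and that $K$ is the
divergence of a field bounded by $C\delta\rho_D$.
\end{proof}

\section{Properties of the comparison functions}\label{sec:comp}

In this section and the next, $(A,\fa)$ is regular. Define
\[
G_z(s)=J(z)s-\tau\nabla J(z)\cdot\ff(s),\qquad Sv(y)=\int_{\R^d}G_z(v(y-z))\,dz,
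\]
so that $Sv=J*v-\tau\Div J*\ff(v)$. By \eqref{eq:J}, we have
$0\le G_z'\le2J(z)$. Also $\int G_z(s)\,dz=s$. Hence $S$ preserves order and
constants and is nonexpansive in $L^1$. As it commutes with translations, it
does not increase the total variation.

Given a smooth $v^0$, the \emph{comparison functions} $v^m$ are defined by
requiring that each pair $(\bar v,v)=(v^{m-1},v^m)$ satisfy
\begin{equation}\label{eq:comp}
(v-J*\bar v)+(v-Sv)=\tau\Div\fa(\nabla A(v)).
\end{equation}
We set $v_\tau(t)=v^{\lceil t/\tau\rceil}$. With a solution of \eqref{eq:comp}
we associate the functions
\begin{equation}\label{eq:beta}
\beta(\cdot,c)=J*\bigl(|v-c|+|\bar v-c|\bigr)\quad(c\in\R),\qquad\gamma(y)=\beta(y,v(y)).
\end{equation}
From \eqref{eq:comp} and $0\le G_z'\le2J$ we get
\begin{equation}\label{eq:gamma}
\tau|g|\le2\gamma,\qquad\|\gamma\|_1\le C\tau\|\nabla v\|_1+\|v-\bar v\|_1.
\end{equation}

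\begin{prop}\label{prop:comp}
Let $v^0$ be smooth, with
\begin{equation}\label{eq:v0}
|v^0|\le M,\qquad\|\nabla v^0\|_1+\|\Div\fa(\nabla A(v^0))\|_1\le N.
\end{equation}
Then there is a unique sequence $(v^m)$ with $|v^m|\le M$. Its terms are smooth, and
\[
\|\nabla v^m\|_1\le N,\qquad\sum_{m\ge1}\tau\,\cK(v^m)\le\frac N\alpha,\qquad
\frac{\|v^m-v^{m-1}\|_1}\tau+\|g^m\|_1\le CN.
\]
\end{prop}

\begin{proof}
Equation \eqref{eq:comp} reads $v=\cR_{\tau/2}\bigl(\frac12(J*\bar v+Sv)\bigr)$.
The argument of $\cR_{\tau/2}$ is smooth for bounded $v$. The right side is a
$\frac12$-contraction of $\{v\in L^1:|v|\le M\}$, which gives existence,
uniqueness and smoothness. By \eqref{eq:curv},
$\|\nabla v\|_1+\alpha\tau\cK(v)\le\|\nabla\bar v\|_1$, and the first two
bounds follow.

The contraction properties give $\|v^{m+1}-v^m\|_1\le\|v^m-v^{m-1}\|_1$. Since
$v^0=\cR_{\tau/2}(v^0-\frac\tau2g^0)$, they also give
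\[
\|v^1-v^0\|_1\le\|J*v^0-v^0\|_1+\|Sv^0-v^0\|_1+\tau\|g^0\|_1\le CN\tau.
\]
The bound on $g^m$ now follows from \eqref{eq:gamma}.
\end{proof}

\section{The discrete Kuznetsov inequality}\label{sec:key}

For a nodal vector $u$ and a smooth function $v$ let
\[
\cL(u,v)=\sum_jm_j\int_{\T}\rho(x_j-y)\,|u_j-v(y)|\,dy.
\]
Since $\rho(x_j-y)\le C\rho(x-y)$ when $\chi_j(x)>0$, we have
\begin{equation}\label{eq:Lerr}
|\cL(u,v)-\err(u,v)|\le C\delta\|\nabla v\|_1.
\end{equation}

\begin{prop}\label{prop:key}
There is $\eps=\eps(d,\alpha,\Lambda)>0$ with the following property. Assume
\eqref{eq:scales}. Let $(\bar u,u)$ satisfy \eqref{eq:scheme}, and let the
smooth functions $\bar v,v$ satisfy \eqref{eq:comp}. Then
\begin{equation}\label{eq:key}
\frac{\cL(u,v)-\cL(\bar u,v)}{\Dt}+\frac{\cL(u,v)-\cL(u,\bar v)}\tau
\le C\bigl(\delta\,\cN+\tau\,\cK(v)\bigr),
\end{equation}
where
\[
\cN=\|\nabla v\|_1+\|\nabla\bar v\|_1+\tau^{-1}\|v-\bar v\|_1+\|\sigma\|_1+\int_{\T}|\sigma||\nabla\nn|.
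\]
\end{prop}

Note that the right side does not involve the discrete solution. The proof
occupies the rest of this section.

Equation \eqref{eq:scheme} expresses $\bar u$ as a continuous function of $u$.
By density we may therefore assume that $\omega_D>0$ for all $D$. By
\eqref{eq:gamma} and \eqref{eq:hess},
\begin{equation}\label{eq:N}
\|\gamma\|_1\le C\tau\cN,\qquad\|\nabla\sigma\|_1\le C\cN.
\end{equation}

\subsection{Notation and doubling of variables}
From now on the functions $q,\pi,\Theta,\Gamma,\Gamma'$ of \eqref{eq:cell} are
evaluated at $\xi=w(y)$. They thus depend on $D$ and $y$. So do the quantities
$s,\da,\fd$ of Lemma~\ref{lem:alg}, formed with $P=\nabla_DA(u)$ and
$Q=\nabla w(y)$. We write $\one_I$ for the indicator function of
$\{y:v(y)\in I_D\}$, and $\FF_D$ for $\FF_D(u)$. The symbol $\nabla$ refers to
$y$. The chain rule for Lipschitz functions gives, a.e.,
\begin{equation}\label{eq:grad}
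\nabla\Theta=-\pi Q,\qquad\partial_l\Gamma=Q_l\,\Gamma'.
\end{equation}
For a function $\Psi$ of $D$ and $y$ put
\[
\av\Psi=\sum_Dm_D\int_{\T}\rho_D\,\Psi\,dy.
\]
If $\Psi$ does not depend on $D$, then $|\av\Psi|\le C\|\Psi\|_1$. The two
dissipation terms are
\[
\DD=\av{\pi\fd},\qquad\VV=\av{h_D^{-1}\omega_D\one_I}.
\]
By \eqref{eq:scales},
\begin{equation}\label{eq:V}
\av{\omega_D\one_I}\le\delta^{-1}\av{\omega_D\one_I}\le\tau^{-1}\av{\omega_D\one_I}\le\eps^2\VV.
\end{equation}

For fixed $y$, let $Z_D(y)$ be the discrete gradient of the nodal vector with
entries $\rho(x_j-y)H(u_j-v(y))$. By (G2),
\begin{equation}\label{eq:null0}
\sum_Dm_D\,b\cdot Z_D(y)=0\qquad\text{for all }b\in\R^d,\ y\in\T.
\end{equation}

\begin{lem}\label{lem:Z}
We have
\begin{equation}\label{eq:Z}
\bigl|Z_D-\rho_Dq-\Theta\,(r_D-\nabla\rho_D)\bigr|\le C\delta^{-1}\rho_D\one_I.
\end{equation}
Moreover, for every $b\in L^1(\T;\R^d)$ independent of $D$,
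\begin{equation}\label{eq:null}
|\av{b\cdot q}|\le C\delta^{-1}\|b\|_1.
\end{equation}
\end{lem}

\begin{proof}
Put $\rho_j=\rho(x_j-y)$ and $H_j=H(u_j-v)=H(A(u_j)-w)$. Then
\[
\rho_jH_j=\rho_DH_j+\Theta\rho_j-\Theta\rho_D+(\rho_j-\rho_D)(H_j-\Theta).
\]
Multiply by $\ee_j$ and sum. The third term disappears by (G1). The last one
vanishes unless $v\in I_D$, and $|\ee_j||\rho_j-\rho_D|\le C\rho_D/\delta$. This
proves \eqref{eq:Z}. In particular $|Z_D-\rho_Dq|\le C\rho_D/\delta$, so
\eqref{eq:null} follows from \eqref{eq:null0}.
\end{proof}

Let $\cL^+$ be defined as $\cL$, with $(u_j-v)^+$ in place of $|u_j-v|$.

\begin{lem}\label{lem:double}
We have
\[
\frac{\cL^+(u,v)-\cL^+(\bar u,v)}{\Dt}+\frac{\cL^+(u,v)-\cL^+(u,\bar v)}\tau
\le-\mathcal T_c-\mathcal T_d+\eps^2\VV+C\delta\cN,
\]
where
\begin{align*}
\mathcal T_c&=\sum_Dm_D\int(\ff(v)-\FF_D)\cdot Z_D\,dy-\tau^{-1}\av{\Theta\,(v-Sv)},\\
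\mathcal T_d&=\sum_Dm_D\int\da\cdot Z_D\,dy+\av{\Theta g}.
\end{align*}
\end{lem}

\begin{proof}
Take $z_j=\int\rho(x_j-y)H(u_j-v(y))\,dy$ in \eqref{eq:scheme}. Use the
convexity of the positive part, and \eqref{eq:null0} with
$b=\ff(v(y))-\sigma(y)$. The first quotient is then at most
\[
-\sum_Dm_D\int\bigl(\da+\ff(v)-\FF_D\bigr)\cdot Z_D\,dy.
\]

In the second quotient write $m_j=\sum_D\int_D\chi_j$. Replace $\rho(x_j-y)$ by
$\rho_D(y)$, at a cost $C\frac h{\delta\tau}\|v-\bar v\|_1\le C\delta\cN$. Next
replace $(u_j-\bar v)^+$ by $J*(u_j-\bar v)^+$. By Lemma~\ref{lem:kernel}, this
costs $C\delta\|\nabla\bar v\|_1$. For $j\in V_D$ we have
\[
(u_j-v)^+\le\Theta\,(u_j-v)+\omega_D\one_I,\qquad
J*(u_j-\bar v)^+\ge\Theta\,(u_j-J*\bar v).
\]
So the second quotient is at most
$\tau^{-1}\av{\Theta(J*\bar v-v)+\omega_D\one_I}+C\delta\cN$. It remains to use
\eqref{eq:V} and the equation $J*\bar v-v=v-Sv-\tau g$.
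\end{proof}

\subsection{The convection terms}

\begin{lem}\label{lem:conv}
$\mathcal T_c\ge(\Lambda^{-1}-C\eps^2)\VV-C\delta\cN$.
\end{lem}

\begin{proof}
Fix $D$, let $c_D$ be the midpoint of $I_D$, and put
\[
\eta=\Theta\,(c_D-v),\qquad\Xi=\Theta\,(\ff(v)-\FF_D),\qquad
G_z^*=J(z)c_D-\tau\nabla J(z)\cdot\FF_D.
\]
By (F1) and \eqref{eq:J},
$\tau|\nabla J|\,|\FF_D-\ff(u_D^\pm)|\le J\omega_D/2$. Therefore
\[
G_z(u_D^-)\le G_z^*\le G_z(u_D^+).
\]
It follows that, for $y'=y-z$,
\[
\Theta(y)\bigl(G_z^*-G_z(v(y'))\bigr)\le\Theta(y')\bigl(G_z^*-G_z(v(y'))\bigr)+2J(z)\,\omega_D\one_I(y').
\]
Indeed, if $v(y')<u_D^-$, the common factor is nonnegative and $\Theta(y')=1$.
If $v(y')\ge u_D^+$, it is nonpositive and $\Theta(y')=0$. Otherwise its
modulus is at most $2J(z)\omega_D$. Integrating in $z$ and subtracting $\eta$,
we get
\[
\Theta\,(v-Sv)\le J*\eta-\eta+\tau\Div(J*\Xi)+2\omega_D\,J*\one_I,
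\]
where $\Div$ acts on the components in $\R^d$.

On the other hand, \eqref{eq:Z}, (F1) and (F2) give
\[
(\ff(v)-\FF_D)\cdot Z_D\ge\Bigl(\frac1{\Lambda h_D}-\frac C\delta\Bigr)\rho_D\,\omega_D\one_I+\Xi\cdot(r_D-\nabla\rho_D).
\]
Combining the last two inequalities with \eqref{eq:V}, we obtain
\[
\mathcal T_c\ge(\Lambda^{-1}-C\eps^2)\VV
+\sum_Dm_D\int\Bigl(\Xi\cdot\bigl(r_D+\nabla(J*\rho_D-\rho_D)\bigr)-\eta\,\frac{J*\rho_D-\rho_D}\tau\Bigr).
\]
View $\eta$ and $\Xi$ as functions of the value $v$, and replace them on $I_D$
by the affine interpolants of their endpoint values. By (F1), this changes them
by at most $C\omega_D\one_I$ and makes them $C$-Lipschitz in $v$. By
Lemma~\ref{lem:kernel}, the last sum is therefore bounded in modulus by
$C\av{\delta|\nabla v|+\omega_D\one_I}\le C\delta\cN+C\eps^2\VV$.
\end{proof}

\subsection{The diffusion terms}
The first lemma expresses that the discrete solution cannot stay close to the
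value $v(y)$ on many cells without producing dissipation.

\begin{lem}\label{lem:cross}
For every bounded measurable $\theta\ge0$ on $\T$, independent of $D$,
\[
\av{\theta\,\pi\,\psi(s)}\le C\|\theta\|_\infty\DD+C\delta^{-1}\|\theta\sigma\|_1.
\]
\end{lem}

\begin{proof}
By \eqref{eq:chain}, $|q|\le C\pi s$. Hence
$\pi\psi(|P|)=\fa(P)\cdot q\le\sigma\cdot q+C\pi s|\da|$. By
Lemma~\ref{lem:alg}(i),(ii) and Young's inequality,
\[
\pi\psi(s)\le C_1\,\sigma\cdot q+C_2\,\pi\fd
\]
with fixed constants $C_1,C_2$. Multiply by $\theta$ and apply \eqref{eq:null}
to $b=\theta\sigma$.
\end{proof}

Several error terms will be bounded by $\delta\av{\pi s|\da|}$. By
\eqref{eq:chain} and $h\le\delta^2$, we have
$\delta^{-1}\one_I\le C\delta\pi s$. By Lemma~\ref{lem:alg}(i),
$\delta s|\da|\le\eps\fd+C(\tau/\eps)\psi(s)$. Lemma~\ref{lem:cross} with
$\theta=\tau/\eps\le\eps$ now gives
\begin{equation}\label{eq:small}
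\delta^{-1}\av{|\da|\one_I}+\delta\av{\pi s|\da|}\le C\eps\DD+C\eps^{-1}\delta\cN.
\end{equation}

\begin{lem}\label{lem:diff}
$\mathcal T_d\ge(1-C\eps)\DD-\av{\sigma\cdot\Gamma'}-C\eps^{-1}\delta\cN$.
\end{lem}

\begin{proof}
Insert \eqref{eq:Z} into $\mathcal T_d$. By \eqref{eq:grad} and Lemma~\ref{lem:kernel},
\begin{gather*}
-\int\Theta\,\da\cdot\nabla\rho_D=-\int\rho_D\bigl(\pi\,\da\cdot Q+\Theta g\bigr),\\
\Bigl|\int\Theta\,\da\cdot r_D\Bigr|\le C\delta\int\rho_D\bigl(\pi s|\da|+|\nabla\sigma|\bigr).
\end{gather*}
The terms $\av{\Theta g}$ cancel. By \eqref{eq:small} and \eqref{eq:N},
\[
\mathcal T_d\ge\av{\da\cdot(q-\pi Q)}-C\eps\DD-C\eps^{-1}\delta\cN.
\]
Finally, $\da\cdot(q-\pi Q)=\pi\fd+\da\cdot\Gamma'=\pi\fd-\sigma\cdot\Gamma'$
by \eqref{eq:orth}.
\end{proof}

It remains to estimate the defect term $\av{\sigma\cdot\Gamma'}$. Where the
flux $\sigma$ is large compared with $\eps\gamma$, we integrate by parts. The
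remaining part of the flux is $O(\tau)$ in $L^1$, and \eqref{eq:null} applies to it.

\begin{lem}\label{lem:defect}
$\av{\sigma\cdot\Gamma'}\le(\frac34+C\eps)\DD+C\eps\VV+C\eps^{-1}\delta\cN+C\tau\cK(v)$.
\end{lem}

\begin{proof}
Put $\gamma_D=\beta(\cdot,c_D)+\omega_D$, with $\beta$ as in \eqref{eq:beta}
and $c_D$ the midpoint of $I_D$. By \eqref{eq:J}, and because $\beta$ is
$2$-Lipschitz in $c$,
\begin{equation}\label{eq:gammaD}
|\nabla\gamma_D|\le\gamma_D/\tau,\qquad
\gamma\le\gamma_D\le\gamma+2\omega_D\quad\text{on }\{v\in I_D\}.
\end{equation}
Let $\kappa\in(0,\frac12]$ be a constant to be chosen in (ii). Let
$\zeta=\zeta_0(|Q|/|P|)$, where $\zeta_0$ is a smooth function with values in
$[0,1]$, equal to $1$ on $[\kappa,1/\kappa]$ and supported in
$[\kappa/2,2/\kappa]$. We split $\sigma=\sigma_1+\sigma_2+\sigma_3+\sigma_4$, where
\begin{align*}
\sigma_1&=\min\{|\sigma|,\eps\gamma\}\,\nn,\\
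\sigma_2&=(1-\zeta)(|\sigma|-\eps\gamma)^+\nn,\\
\sigma_3&=\zeta\bigl((|\sigma|-\eps\gamma)^+-(|\sigma|-\eps\gamma_D)^+\bigr)\nn,\\
\sigma_4&=\zeta\,(|\sigma|-\eps\gamma_D)^+\nn.
\end{align*}

\textbf{(i)} The field $\sigma_1$ does not depend on $D$, and it equals
$\sigma$ times a factor in $[0,1]$. By \eqref{eq:null},
Lemma~\ref{lem:alg}(iii) and \eqref{eq:N},
\[
\av{\sigma_1\cdot\Gamma'}=\av{\sigma_1\cdot q}-\av{\pi\,\sigma_1\cdot P}
\le C\delta^{-1}\|\gamma\|_1+\tfrac12\DD\le C\delta\cN+\tfrac12\DD.
\]

\textbf{(ii)} Where $\zeta\ne1$, either $|Q|\le\kappa|P|$ or
$|P|\le\kappa|Q|$. In both cases
$|\sigma||P|\le\kappa^\alpha\psi(s)\le C\kappa^\alpha\fd$, by \eqref{eq:U} and
Lemma~\ref{lem:alg}(ii). Since $|\Gamma'|\le C\pi|P|$, we can fix
$\kappa=\kappa(d,\alpha,\Lambda)$ so that
$\av{\sigma_2\cdot\Gamma'}\le\frac14\DD$.

\textbf{(iii)} By \eqref{eq:gammaD} and \eqref{eq:chain},
$|\sigma_3\cdot\Gamma'|\le C\eps h_D^{-1}\omega_D\one_I$. Hence
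$\av{\sigma_3\cdot\Gamma'}\le C\eps\VV$.

\textbf{(iv)} The field $\sigma_4$ is Lipschitz in $y$. On its support, $|Q|$
is comparable to $|P|>0$, and $\Gamma'=\sum_l|Q|^{-1}\nn_l\,\partial_l\Gamma$
by \eqref{eq:grad}. Integration by parts gives
\begin{equation}\label{eq:ibp}
\int\rho_D\,\sigma_4\cdot\Gamma'
=-\int\frac{\nn\cdot\nabla\rho_D}{|Q|}\,\sigma_4\cdot\Gamma
-\int\rho_D\,\Gamma\cdot\sum_l\partial_l\Bigl(\frac{\nn_l}{|Q|}\sigma_4\Bigr).
\end{equation}
By \eqref{eq:orth} and \eqref{eq:chain},
\[
|\sigma_4\cdot\Gamma|\le|\sigma\cdot\Gamma|=|\da\cdot\Gamma|\le C|\da||P|\one_I.
\]
So the first term on the right of \eqref{eq:ibp}, summed over $D$ with weights
$m_D$, is at most $C\delta^{-1}\av{|\da|\one_I}$. This is controlled by
\eqref{eq:small}.

Consider the second term, and let $E=\{|\sigma|>\eps\gamma\}$. This set does
not depend on $D$. The integrand vanishes a.e.\ outside
$\{v\in I_D\}\cap\{|\sigma|>\eps\gamma_D\}$, which is contained in $E$. The
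derivatives of $\nn$, $|Q|^{-1}$, $\zeta$ and $|\sigma|$ each contribute at
most $Ck(|Q|)|D^2w|/|Q|$ to the sum over $l$. The derivative of $\gamma_D$
contributes at most $C\gamma_D/(\tau|Q|)$. Using $|\Gamma|\le C|Q|$, and then
\eqref{eq:hess}, \eqref{eq:gamma} and \eqref{eq:gammaD}, we find
\begin{equation}\label{eq:three}
\begin{split}
\Bigl|\Gamma\cdot\sum_l\partial_l\Bigl(\frac{\nn_l}{|Q|}\sigma_4\Bigr)\Bigr|
&\le C\one_I\one_E\Bigl(k(|Q|)|D^2w|+\frac{\gamma_D}\tau\Bigr)\\
&\le C\one_I\Bigl(\frac\gamma\tau\one_E+|\sigma||\nabla\nn|+\frac{\omega_D}\tau\Bigr).
\end{split}
\end{equation}
Define
\[
\theta=\eps^2\Bigl(\frac\gamma{|\sigma|}\one_E+\tau|\nabla\nn|\,\one_{\{\tau|\nabla\nn|\le1\}}\Bigr).
\]
This function does not depend on $D$. It satisfies $0\le\theta\le2\eps$ and, by
\eqref{eq:N}, $\|\theta\sigma\|_1\le C\tau\cN$. By \eqref{eq:chain},
\[
|\sigma|\one_I\le Ch_D\,\pi|P||\sigma|\le C\eps^2\tau\,\pi\psi(s).
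\]
Where $\tau|\nabla\nn|>1$, we use instead
$|\sigma||\nabla\nn|\le\tau|\sigma||\nabla\nn|^2$. The right side of
\eqref{eq:three} is therefore at most
\[
C\bigl(\theta\,\pi\psi(s)+\tau|\sigma||\nabla\nn|^2+\tau^{-1}\omega_D\one_I\bigr).
\]
Lemma~\ref{lem:cross} and \eqref{eq:V} now give
\[
\av{\sigma_4\cdot\Gamma'}\le C\eps\DD+C\eps^2\VV+C\eps^{-1}\delta\cN+C\tau\cK(v).
\]
Adding (i)--(iv) proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
By Lemmas \ref{lem:double}, \ref{lem:conv}, \ref{lem:diff} and
\ref{lem:defect}, the left side of \eqref{eq:key}, written for $\cL^+$, is at most
\[
-(\tfrac14-C\eps)\DD-(\Lambda^{-1}-C\eps)\VV+C\eps^{-1}\delta\cN+C\tau\cK(v).
\]
Fix $\eps$ so small that the first two terms are nonpositive. The symmetry
\eqref{eq:sym}, together with $v\mapsto-v$, preserves \eqref{eq:comp}. It gives
the same bound for $\cL-\cL^+$.
\end{proof}

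\section{Error estimate and statement of the main result}\label{sec:main}

From now on $\eps$ is fixed. The constants $C$ may also depend on $T$, on $M$
and on a bound for $A(M)-A(-M)$.

\begin{theo}\label{th:main}
Let $d\ge1$ and $1<p<\infty$. Let $\ff$ be Lipschitz continuous, let $A$ be
continuous and nondecreasing, and assume \eqref{eq:U}--\eqref{eq:data}. Put
\[
N=1+|u_0|_{BV}+\|\mu_0\|_1.
\]
Then \eqref{eq:P} has a unique entropy solution $u$. For any mesh and numerical
flux satisfying {\rm(G1)--(G3)} and {\rm(F1)--(F2)}, any $\Dt>0$ and any $u^0$
with $|u^0_j|\le M$, the scheme \eqref{eq:scheme} has a solution, and every
solution satisfies
\begin{equation}\label{eq:main}
\sup_{0\le t\le T}\err\bigl(u_h(t),u(t)\bigr)\le\err(u^0,u_0)+CN\,h^{1/2}.
\end{equation}
The constant $C$ depends only on $d$, $\alpha$, $\Lambda$, $\Lip\ff$, $T$, $M$
and an upper bound for $A(M)-A(-M)$.
\end{theo}

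For the natural choice $u_j^0=m_j^{-1}\int\chi_ju_0$ we have
$\err(u^0,u_0)\le Ch|u_0|_{BV}$. Indeed, let $\tilde u_j$ be the mean of $u_0$
over the ball $B(x_j,h)$. Then
$\err(u^0,u_0)\le2\err(\tilde u,u_0)\le Ch|u_0|_{BV}$.

\begin{proof}
\textbf{(i)} \emph{Comparison for regular pairs.} Let $(A,\fa)$ be regular,
with $\varphi(1)\le2/\alpha$, and assume \eqref{eq:scales} and \eqref{eq:v0}.
Let $(u^n)$ solve the scheme \emph{with residual} $r\le1$. By this we mean that
$(\bar u^n,u^n)$ satisfies \eqref{eq:scheme} for some $\bar u^n$ with
\[
\sum_jm_j|\bar u^n_j-u_j^{n-1}|\le r\Dt,\qquad1\le n\le\lceil T/\Dt\rceil.
\]
We claim that
\begin{equation}\label{eq:step1}
\sup_{t\le T}\err\bigl(u_h(t),v_\tau(t)\bigr)\le\err(u^0,v^0)+CN\sqrt\tau+Cr.
\end{equation}

Put $L_{n,m}=\cL(u^n,v^m)$ and $\cK_m=\cK(v^m)$. By
Proposition~\ref{prop:comp}, \eqref{eq:energy} and the Cauchy--Schwarz
inequality, the quantity $\cN$ at step $m$ is at most $C(N+\sqrt{N\cK_m})$.
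Proposition~\ref{prop:key} gives, for $n,m\ge1$,
\begin{equation}\label{eq:rec}
\frac{L_{n,m}-L_{n-1,m}}{\Dt}+\frac{L_{n,m}-L_{n,m-1}}\tau\le e_m,
\end{equation}
where $e_m=r+C(N\sqrt\tau+\sqrt{N\tau\cK_m}+\tau\cK_m)$. Since
$\sum_m\tau\cK_m\le N/\alpha$, we have
\[
e_1\le CN,\qquad\sum_{m\tau\le T+1}\tau e_m\le CN\sqrt\tau+Cr.
\]
Moreover, $|L_{n,m}-L_{n,m-1}|\le CN\tau$. Hence
$L_{0,m}\le L_{0,0}+CNm\tau$. Using \eqref{eq:rec} with $m=1$, we also get
$L_{n,0}\le L_{0,0}+CN(\tau+n\Dt)$.

We solve the recursion as in the theory of nonlinear semigroups \cite{CL,Ko}. Let
\[
\theta=\frac\tau{\tau+\Dt},\qquad
d_{n,m}=\bigl((n\Dt-m\tau)^2+n\Dt^2+m\tau^2\bigr)^{1/2}.
\]
Direct calculation shows that
$\theta d_{n-1,m}^2+(1-\theta)d_{n,m-1}^2=d_{n,m}^2$. By concavity of the
square root, $\theta d_{n-1,m}+(1-\theta)d_{n,m-1}\le d_{n,m}$. Inequality
\eqref{eq:rec} reads
$L_{n,m}\le\theta L_{n-1,m}+(1-\theta)(L_{n,m-1}+\tau e_m)$. Induction on $n+m$
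therefore yields
\[
L_{n,m}\le L_{0,0}+CN(\tau+d_{n,m})+\sum_{i=1}^m\tau e_i.
\]
For $n=\lceil t/\Dt\rceil$ and $m=\lceil t/\tau\rceil$ we have
$d_{n,m}\le C\sqrt\tau$. Together with \eqref{eq:Lerr}, this proves
\eqref{eq:step1}.

\textbf{(ii)} \emph{A Cauchy estimate.} Let $\tau'\le\tau\le\eps^2$. Apply
\eqref{eq:step1}, for both $\tau$ and $\tau'$, to one and the same exact
solution of a Cartesian scheme from Section~\ref{sec:ex}. Take this scheme so
fine that its parameter $h$ is at most $\eps^2\tau'$ and its initial error is
at most $\sqrt\tau$. The triangle inequality gives
\begin{equation}\label{eq:step2}
\sup_{t\le T}\|v_\tau(t)-v_{\tau'}(t)\|_1\le CN\sqrt\tau.
\end{equation}

\textbf{(iii)} \emph{The entropy solution.} We return to the given pair
$(A,\fa)$. Let $v_{\nu,\tau}$ be the comparison function for $(A_\nu,\fa_\nu)$
with the datum $v^0_\nu$ of Lemma~\ref{lem:init}(ii). This datum satisfies
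\eqref{eq:v0}. Choose $\tau_\nu\to0$. By Proposition~\ref{prop:comp} and the
Arzel\`a--Ascoli argument, a subsequence of $v_{\nu,\tau_\nu}$ converges in
$L^1(\T)$, uniformly on $[0,T]$. Its limit $u$ belongs to $\Lip([0,T];L^1)$,
with $u(0)=u_0$ and $|u|\le M$. By Lemma~\ref{lem:compact},
$A(u)\in L^p(0,T;W^{1,p})$ and $\sigma_\nu\to\fa(\nabla A(u))$ in $L^1(\Pi)$.

The monotonicity of $G_z$ gives
$|Sv-c|\le J*|v-c|-\tau\Div J*\mathfrak q_c(v)$. Multiply \eqref{eq:comp} by
$\sign(v-c)$ and use Kato's inequality for the smooth function $w=A_\nu(v)$. We obtain
\begin{multline*}
\frac{|v-c|-|\bar v-c|}\tau+\frac{(\mathrm{Id}-J*)(|v-c|+|\bar v-c|)}\tau+\Div J*\mathfrak q_c(v)\\
\le\Div\bigl[\sign(w-A_\nu(c))\,\sigma_\nu\bigr].
\end{multline*}
The second term is $O(\tau)$ in the sense of distributions, because $J$ is
even. The bracket on the right converges in $L^1(\Pi)$ to the bracket in
\eqref{eq:entropy}, because $\fa(\nabla A(u))=0$ a.e.\ on $\{A(u)=A(c)\}$. Thus
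$u$ is an entropy solution. It is unique by \eqref{eq:contraction}.

\textbf{(iv)} \emph{Conclusion.} Discrete solutions exist and are bounded by
$M$, by Proposition~\ref{prop:exist}. If $h>\eps^4$, then \eqref{eq:main} is
trivial. Otherwise set $\tau=h/\eps^2$, so that \eqref{eq:scales} holds. A
given discrete solution involves finitely many numbers. It therefore solves the
scheme for $(A_\nu,\fa_\nu)$ with a residual $r_\nu\to0$. For large $\nu$,
\eqref{eq:step1} and \eqref{eq:step2} give
\[
\err\bigl(u_h(t),u(t)\bigr)\le\err(u^0,v_\nu^0)+CN\sqrt\tau+Cr_\nu+\|v_{\nu,\tau_\nu}(t)-u(t)\|_1.
\]
Let $\nu\to\infty$ along the subsequence of (iii).
\end{proof}

Since \eqref{eq:main} is linear in $N$, it also gives a rate for arbitrary $BV$ data.

\begin{cor}\label{cor:BV}
Assume the hypotheses of Theorem~\ref{th:main} except \eqref{eq:data}, and let
$u$ be an entropy solution of \eqref{eq:P}. Then
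\[
\sup_{0\le t\le T}\err\bigl(u_h(t),u(t)\bigr)\le\err(u^0,u_0)+Ch^{1/(2p+2)},
\]
where $C$ also depends on $p$ and $|u_0|_{BV}$.
\end{cor}

\begin{proof}
Take $u_\lambda$ from Lemma~\ref{lem:init}(i). Put
$\sigma=\fa(\nabla A(u_\lambda))$ and $e=\|u_\lambda-u_0\|_1$. Testing the
equation for $u_\lambda$ with $A(u_\lambda)-A(0)$ and using \eqref{eq:growth},
we get $\|\sigma\|_1\le\|\sigma\|_{L^{p'}}\le C(e/\lambda)^{1-1/p}$. Comparing
the $BV$ function $u_\lambda-u_0=\lambda\Div\sigma$ with its mollification at
scale $r$, we get $e\le C(r+\lambda\|\sigma\|_1/r)$ for all $r>0$. Hence
$e^2\le C\lambda\|\sigma\|_1$, and so $e\le C\lambda^{1/(p+1)}$.

Theorem~\ref{th:main} applies to the datum $u_\lambda$, with
$N\le C+e/\lambda$. By \eqref{eq:contraction}, the error is at most
$\err(u^0,u_0)+2e+C(1+e/\lambda)\sqrt h$. We may assume $h\le1$, and we take
$\lambda=\sqrt h$.
\end{proof}

\section{On optimality and on the choice of the scheme}\label{sec:rem}

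$\bullet$ The exponent in Theorem~\ref{th:main} is sharp for every $p$, by the
classical example of a transported jump. Take $d=1$, $\ff(u)=u$,
$u_0=\one_{(0,1/2)}$, and any $A$ that is constant on $[0,1]$. Use control
volumes $(jh,(j+1)h)$ with $1/h$ even, so that $u_0$ is represented exactly.
Take $\Dt=h$, the upwind flux and $\mu=1$. One step multiplies the $\ell$th
Fourier coefficient of $\sum_ju_j\chi_j$ by a factor of modulus at most
$(1+3(1-\cos2\pi\ell h))^{-1}$. Choose $\ell$ odd in $[h^{-1/2},h^{-1/2}+2]$.
At time $T$ this coefficient has lost a fixed fraction of its modulus, whereas
the exact coefficient keeps the modulus $1/(\pi\ell)$. The $L^1$ error is thus
at least $ch^{1/2}$. We do not claim that the exponent in
Corollary~\ref{cor:BV} is sharp.

$\bullet$ The schemes satisfy a maximum principle, but they need not be
monotone. Consider the $p$-Laplacian on equilateral triangles, linearized at an
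affine state whose gradient is parallel to $\ee_i+\ee_j$. Its $(i,j)$ entry is
a positive multiple of $\frac{p-2}4-\frac12$, which has the wrong sign for $p>4$.

$\bullet$ Our DDFV scheme differs from that of \cite{ABK} in the way the two
meshes are coupled. The penalization operator of \cite[Section~3.4]{ABK}, whose
best choice is left open there, is replaced by the last component of
\eqref{eq:pen} and by the $O(h)$ viscosity in \eqref{eq:flux}. The use of a
penalization that vanishes on affine functions follows \cite{SUSHI}. Both
ingredients are needed in our proof, for \eqref{eq:chain} and for (F2)
respectively. We obtain no rate for the original penalization, nor for a
general monotone flux with $\mu=0$.

$\bullet$ Unlike \cite{ABK}, we have not treated boundary conditions, source
terms or non-Lipschitz convective fluxes. The Dirichlet problem would require
an additional analysis of boundary layers.

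\section*{Appendix A: Proofs of the approximation lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:compact}]
By \eqref{eq:energy}, $\int\psi_\nu(|Q_\nu|)$ is bounded uniformly in $t$ and
$\nu$. By \eqref{eq:U}, for $s\ge1$ we have
$s^\alpha\le\varphi_\nu(s)/\varphi_\nu(1)\le s^{1/\alpha}$. So $Q_\nu$ and
$\sigma_\nu$ are bounded in $L^{1+\alpha}(\Pi)$. By \eqref{eq:hess} and the
Cauchy--Schwarz inequality, $\nabla\sigma_\nu$ is bounded in $L^1(\Pi)$.

It follows that $\sigma_\nu(t,x+z)-\sigma_\nu(t,x)\to0$ in measure as $z\to0$,
uniformly in $\nu$. The maps $\fa_\nu^{-1}$ converge locally uniformly to
$\fa^{-1}$, so they are locally equicontinuous. Hence the same statement holds
for $Q_\nu=\fa_\nu^{-1}(\sigma_\nu)$, and by equi-integrability it holds in
$L^1(\Pi)$. Thus $Q_\nu$ is approximated in $L^1(\Pi)$ by its spatial
mollifications, uniformly in $\nu$. Each of these converges in $L^1(\Pi)$ as
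$\nu\to\infty$, since $w_\nu\to A(v)$ in $L^1(\Pi)$. Therefore
$Q_\nu\to\nabla A(v)$ in $L^1(\Pi)$.

Vitali's theorem gives the convergence of $\sigma_\nu$. Fatou's lemma and
\eqref{eq:growth} give $\nabla A(v)\in L^p(\Pi)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:init}]
(i) Let $\phi_\nu\to u_0$ be mollifications of $u_0$, and let
$v_{\nu}^\lambda=\cR_\lambda\phi_\nu$ for the pair $(A_\nu,\fa_\nu)$. By
Lemma~\ref{lem:res}, $|v_\nu^\lambda|\le M$ and
$\|\nabla v_\nu^\lambda\|_1+\alpha\lambda\cK_\nu(v_\nu^\lambda)\le|u_0|_{BV}$.
Also $|g_\nu|\le2M/\lambda$. The sequence is relatively compact in $L^1$. By
Lemma~\ref{lem:compact}, applied to functions independent of $t$, each limit
point $u_\lambda$ has the stated properties.

(ii) Let $u_\lambda$ be any such limit point, and put $w=A(u_\lambda)$,
$w_0=A(u_0)$. For $z\in W^{1,p}(\T)$ with $|z|\le1$, mollification of $z$ shows that
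\[
\int(u_\lambda-u_0)z+\lambda\int\bigl(\fa(\nabla w)-\fa(\nabla w_0)\bigr)\cdot\nabla z
=-\lambda\int\fa(\nabla w_0)\cdot\nabla z\le\lambda\|\mu_0\|_1.
\]
We use a device of Blanchard and Porretta \cite{BP}. Let $\zeta$ be smooth with
$|\zeta|\le1$, and let $z$ be the truncation of $\eta^{-1}(w-w_0)+\zeta$ to
$[-1,1]$. By monotonicity of $\fa$, the second integral is at least
\[
-\int_{\{|w-w_0|\le2\eta\}}|\fa(\nabla w)-\fa(\nabla w_0)|\,|\nabla\zeta|.
\]
This tends to $0$ as $\eta\downarrow0$, because $\nabla w=\nabla w_0$ a.e.\ on
$\{w=w_0\}$. Hence
\[
\int_{\{w\ne w_0\}}|u_\lambda-u_0|+\int_{\{w=w_0\}}(u_\lambda-u_0)\zeta\le\lambda\|\mu_0\|_1.
\]
Letting $\zeta\to\sign(u_\lambda-u_0)$ a.e., we get
$\|u_\lambda-u_0\|_1\le\lambda\|\mu_0\|_1$.

Since this holds for every limit point,
$\limsup_\nu\|v_\nu^\lambda-\phi_\nu\|_1\le\lambda\|\mu_0\|_1$ for each
$\lambda$. Choose $\lambda_\nu\to0$ so slowly that
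$\|v_\nu^{\lambda_\nu}-\phi_\nu\|_1\le\lambda_\nu(\|\mu_0\|_1+1)$ for large
$\nu$. Then $v_\nu^0=v_\nu^{\lambda_\nu}$ has all the required properties.
\end{proof}

\end{document}
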